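\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dd}{\mathsf{d}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\title[The CLR inequality with the semi-classical constant]{The Cwikel-Lieb-Rozenblum inequality with the semi-classical constant and a remainder of sharp order}
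\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the number of bound states of a Schr\"odinger operator differs from the phase space volume by at most a constant times the total variation of a power of the potential. The bound is scale invariant, it covers relativistic operators and surface potentials, and it gives Weyl's law with the optimal remainder for discontinuous and unbounded potentials.
\end{abstract}

\maketitle

\section{Introduction}

Let $N(T)$ be the number of negative eigenvalues of a self-adjoint operator $T$, counted with multiplicities. For $0<s<d/2$, the Cwikel-Lieb-Rozenblum inequality \cite{C,L,R,D} bounds this number for the operator $(-\Delta)^s-V$ in $L_2(\R^d)$ by a multiple of the classically allowed volume in phase space,
\begin{equation}\label{eq:clr}
 N\big((-\Delta)^s-V\big)\leq C_{d,s}\,L_{0,d}^\cl\int_{\R^d}V_+^{d/2s}\,dx,
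 \qquad L_{0,d}^\cl:=\frac{2^{-d}\pi^{-d/2}}{\Gamma(d/2+1)}\,.
\end{equation}
Here $t_\pm:=\max\{0,\pm t\}$. Weyl's law says that for strong coupling \eqref{eq:clr} becomes an asymptotic equality with $1$ in place of $C_{d,s}$. The inequality itself is false with this constant. For instance, Frank and Laptev \cite{FL} showed that the case $s=1/2$ is equivalent to a bound for potentials supported on a hyperplane, and that there $4\leq C_{2,1/2}\leq 6.04$ for the best constant. See \cite{FLW,HKRV} for the known bounds on the constants in \eqref{eq:clr}, and \cite{RS} for recent progress on sums of eigenvalues.

In this paper we ask how far the number of eigenvalues can be from the phase space volume. The answer is simplest for the Laplacian in three dimensions, where it reads
\begin{equation}\label{eq:three}
 \left|N(-\Delta-V)-\frac1{6\pi^2}\int_{\R^3}V_+^{3/2}\,dx\right|\leq C\int_{\R^3}|\nabla V|
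\end{equation}
with an absolute constant $C$. The gradient may be a measure. We prove the corresponding inequality for all $d\geq2$ and $0<s<d/2$, and hence for surface potentials. We also give a version for arbitrary potentials, which contains both \eqref{eq:clr} and Weyl's law under minimal assumptions.

Applied to $-\hbar^2\Delta-V$, our inequality gives Weyl's law with the remainder $O(\hbar^{1-d})$, whose order is best possible. For smooth coefficients this remainder goes back to H\"ormander \cite{H} and, in the semi-classical setting, to work such as \cite{HR}. Its extension to less regular coefficients has been studied by Bronstein and Ivrii \cite{BI}, Zielinski \cite{Z}, Mikkelsen \cite{M}, and C\'ardenas and Lafleche \cite{CL}. These works obtain the sharp order when the potential has a gradient with some modulus of continuity; in \cite{M}, where no non-critical condition is imposed, the class is $C^{1,1/2}$. Their constants depend on the potential through such norms. We need no continuity, boundedness or non-critical condition, and the dependence on the potential is explicit and scale invariant. For sums of eigenvalues, inequalities with a gradient term and a constant arbitrarily close to the semi-classical one are due to Nam \cite{N} and Seiringer and Solovej \cite{SS}. Their variational methods do not apply to the number of eigenvalues.

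The proof does not approximate the time evolution. We first reduce the problem to a model operator, by expanding in the frame of Frazier and Jawerth \cite{FJ}. This step is in the spirit of Fefferman and Phong \cite{F}; see also \cite{T}. We then cut momentum space into pieces in each of which all particles move to the same side. Outside a piece we add an absorbing term. A determinant of the resulting operator can be computed by a positive commutator argument, which adapts the ideas of Mourre \cite{Mo} and of Jensen, Mourre and Perry \cite{JMP}. The main new point is an exact inclusion-exclusion formula, implemented by a unitary operator, which expresses the number of eigenvalues through these determinants. The only errors are commutators with the momentum cut-offs, and these are controlled by the total variation.

\section{Potentials of bounded variation}

\subsection{Main results}

It is convenient to describe the potential by the local momentum. We write $t^{[a]}:=|t|^a\sgn t$ and
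$$
 V=v^{[2s]},\qquad N_s(v):=N\big((-\Delta)^s-V\big).
$$
We always assume that $v\in L_{d,\loc}(\R^d)$ is real and that $v_+\in L_d(\R^d)$. The operator is defined by its quadratic form on $\{u\in H^s(\R^d):\,V_-^{1/2}u\in L_2\}$. For a locally integrable function $F$ we denote by $\int|\nabla F|\in[0,\infty]$ its total variation.

\begin{theorem}[\textbf{CLR inequality with the semi-classical constant}]\label{main1}
Let $d\geq2$ and $0<s<d/2$. There is a constant $C$, depending only on $d$ and $s$, such that
\begin{equation}\label{eq:main1}
 \left|N_s(v)-L_{0,d}^\cl\int_{\R^d}v_+^d\,dx\right|\leq C\int_{\R^d}\big|\nabla v^{[d-1]}\big|\,.
\end{equation}
\end{theorem}

For $d=3$ and $s=1$ this is \eqref{eq:three}. Next, let $H(v)$ be the Laplacian in the halfspace $\R^{d+1}_+$ with the boundary condition $\partial u/\partial\nu=vu$, that is, the operator of the form $\iint|\nabla u|^2\,dx\,dy-\int v|u(x,0)|^2\,dx$. It is shown in \cite[Thm.~3.2]{FL} that $N(H(v))=N(\sqrt{-\Delta}-v)$ if $v$ is form-compact with respect to $\sqrt{-\Delta}$. Hence the case $s=1/2$ gives

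\begin{theorem}[\textbf{Surface potentials}]\label{main2}
Let $d\geq2$. For all real $v\in L_d(\R^d)$,
$$
 \left|N(H(v))-L_{0,d}^\cl\int_{\R^d}v_+^d\,dx\right|\leq C_d\int_{\R^d}\big|\nabla v^{[d-1]}\big|\,.
$$
\end{theorem}

Theorem \ref{main1} is the case $w=v$ of the following bound, in which no regularity of $v$ is assumed.

\begin{theorem}[\textbf{Arbitrary potentials}]\label{main3}
Let $d\geq2$ and $0<s<d/2$. There is a constant $C$, depending only on $d$ and $s$, such that for all $v$ and all real $w\in L_{d,\loc}(\R^d)$,
\begin{equation}\label{eq:main3}
 \left|N_s(v)-L_{0,d}^\cl\int_{\R^d}v_+^d\,dx\right|
 \leq C\left(\int_{\R^d}\big|\nabla w^{[d-1]}\big|+\int_{\R^d}\big|v^{[d]}-w^{[d]}\big|\,dx\right).
\end{equation}
\end{theorem}

For $v\geq0$ the choice $w=0$ gives \eqref{eq:clr}, and approximation of $v$ by step functions $w$ gives Weyl's law for all $0\leq v\in L_d$. The proof of Theorem \ref{main3} is completed in Subsection~\ref{sec:cut}. We do not determine the best value of $C$, nor that of the constant in \eqref{eq:clr}.

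\begin{corollary}\label{weyl}
Let $d\geq2$ and $0<s<d/2$. Assume that $\int|\nabla v^{[d-1]}|<\infty$, or that $v^{[d-1]}$ is locally of bounded variation, $v$ is bounded below and $v_+$ has compact support. Then
\begin{equation}\label{eq:weyl}
 N_s(\alpha v)=\alpha^dL_{0,d}^\cl\int_{\R^d}v_+^d\,dx+O(\alpha^{d-1})\qquad\text{as }\alpha\to\infty .
\end{equation}
\end{corollary}

\begin{proof}
The first case is immediate. In the second case we have $\tilde v\leq v\leq v_+$, where $\tilde v$ equals $v$ in a large ball and a negative constant outside. The first case applies to $\tilde v$ and to $v_+$.
\end{proof}

\subsection{Additional remarks}

\subsubsection{The order of the remainder}
Let $v(x)=2/(1+|x|^2)$. By stereographic projection (see \cite{B}), $N_s(\alpha v)$ is the total dimension of the spaces of spherical harmonics on $\mathbb S^d$ whose degree $l$ satisfies $\Gamma(l+d/2+s)/\Gamma(l+d/2-s)<\alpha^{2s}$. This function of $\alpha$ has jumps of order $\alpha^{d-1}$. Hence $O$ cannot be replaced by $o$ in \eqref{eq:weyl}, even for analytic potentials.

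\subsubsection{Critical coupling constants}
Assume that $v_+\neq0$ and let $\alpha_n:=\inf\{\alpha>0:\,N_s(\alpha v)\geq n\}$. Applying \eqref{eq:main1} just below and just above $\alpha_n$, we find for \emph{every} $n\geq1$
$$
 \left|\alpha_n-\Big(\frac{n}{L_{0,d}^\cl\int v_+^d\,dx}\Big)^{1/d}\right|\leq C\,\frac{\int|\nabla v^{[d-1]}|}{\int v_+^d\,dx}\,.
$$
Note also that the right side of \eqref{eq:three} does not change when a positive constant is subtracted from $V$. Thus \eqref{eq:three} holds uniformly in the energy, and no negative eigenvalue has multiplicity larger than $2C\int|\nabla V|$.

\subsubsection{Rougher potentials}
Let $v\geq0$ be bounded and put $\mu(h):=\sup_{|y|\leq h}\|v^{d-1}(\cdot+y)-v^{d-1}\|_{L_1}$. Let $w^{d-1}$ be a mollification of $v^{d-1}$ on the scale $1/\alpha$. Then \eqref{eq:main3}, applied to $\alpha v$ and $\alpha w$, gives \eqref{eq:weyl} with the remainder $O(\alpha^d\mu(1/\alpha))$.

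\subsubsection{Lieb-Thirring inequalities}
We apply \eqref{eq:main1} to the potentials $(V-\tau)_+$ and integrate against $\gamma\tau^{\gamma-1}d\tau$. For all $\gamma>0$ the coarea formula gives
$$
 \tr\big[(-\Delta)^s-V\big]_-^\gamma\leq\iint\big(|\xi|^{2s}-V(x)\big)_-^\gamma\,\frac{dx\,d\xi}{(2\pi)^d}
 +C_{\gamma,d,s}\int_{\R^d}\Big|\nabla V_+^{\gamma+(d-1)/2s}\Big|\,.
$$

\section{Reduction to a model operator}\label{sec:reduction}

From now on $\cP$ is a positive number not smaller than the expression in parentheses in \eqref{eq:main3}. Since $2s/d<1/2+s/d$, we can fix $r$ with
\begin{equation}\label{eq:r}
 2s<r<d,\qquad 2s/r<1/2+s/d\,.
\end{equation}
A number $0<\delta\leq1/12$, depending only on $d$ and $s$, will be chosen in Subsection \ref{sec:trial}. Implicit constants may depend on $d$, $s$ and $\delta$, but not on $v$ or $w$. We write $t\vee t':=\max\{t,t'\}$ and $D:=-i\nabla$, and $\|\cdot\|_1$ is the trace norm.

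\subsection{Oscillation on the scale of the wavelength}

A dyadic cube $Q$ has side length $\ell_Q\in2^{\mathbb Z}$ and lower corner $x_Q\in\ell_Q\mathbb Z^d$. We put
$$
 \rho(Q,Q'):=1+\frac{|x_Q-x_{Q'}|}{\ell_Q\vee\ell_{Q'}}\,.
$$
We abbreviate $\ell_Q$, $\ell_{Q'}$ and $\rho(Q,Q')$ by $\ell$, $\ell'$ and $\rho$, and call two cubes \emph{adjacent} if $1/2\leq\ell/\ell'\leq2$. Let $\omega_Q$ be the probability density proportional to $(1+|x-x_Q|/\ell_Q)^{-4d}$, and let $\langle h\rangle_Q:=\int h\,\omega_Q\,dx$. Then
\begin{equation}\label{eq:means}
 \langle h\rangle_Q\leq(\ell'/\ell)^d\rho^{4d}\langle h\rangle_{Q'}\qquad\text{if }h\geq0,\ \ell\leq\ell'.
\end{equation}
We define
$$
 \kappa_Q:=\delta/\ell_Q,\qquad v_Q:=\langle(v\vee\kappa_Q)^r\rangle_Q^{1/r},\qquad V_Q:=v_Q^{2s},
$$
$$
 o_Q:=v_Q^{-r}\big\langle|(v\vee\kappa_Q)^r-v_Q^r|\big\rangle_Q\leq2,\qquad n_Q:=v_Q^{-r}\langle v_-^r\rangle_Q\,.
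$$
The cube $Q$ is called \emph{active} if $v_Q\geq2\kappa_Q$. For an active cube,
\begin{equation}\label{eq:active}
 \langle\mathbf 1_{\{v\leq\kappa_Q\}}\rangle_Q\lesssim o_Q,\qquad v_Q^r\lesssim\langle v_+^r\rangle_Q\,.
\end{equation}
The regularity of the potential enters the proof only through the next lemma.

\begin{lemma}\label{osc}
There are finitely many active cubes, and
$$
 \sum_Qo_Q+\sum_{Q\ \mathrm{active}}\min\{1,n_Q\}\lesssim\cP .
$$
\end{lemma}

\begin{proof}
Let $q:=d/(d-1)$ and $a:=r/q<d-1$. If $F$ is locally of bounded variation and $c$ is its mean over the ball $B(x_Q,\ell)$, then
\begin{equation}\label{eq:poincare}
 \langle|F-c|^q\rangle_Q^{1/q}\lesssim[F]_Q:=\ell^{1-d}\int\big(1+|x-x_Q|/\ell\big)^{-3(d-1)}|\nabla F|\,.
\end{equation}
Indeed, let $\ell=1$ and $B_n=B(x_Q,2^n)$. The Sobolev-Poincar\'e inequality in $B_0,\ldots,B_n$ gives $\|F-c\|_{L_q(B_n)}\lesssim2^{n(d-1)}\int_{B_n}|\nabla F|$. We multiply by $2^{-4dn/q}=2^{-4n(d-1)}$ and sum over $n\geq0$.

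With $\kappa=\kappa_Q$, let $F:=(w\vee\kappa)^a$, $G:=(w_-\vee\kappa)^a-\kappa^a$ and
$$
 \beta_Q:=\kappa^{-a}\big([F]_Q+[G]_Q\big)+\kappa^{-r}\sum_\pm\big\langle|(v_\pm\vee\kappa)^r-(w_\pm\vee\kappa)^r|\big\rangle_Q\,.
$$
Let $J(x)$ be the interval between $v(x)$ and $w(x)$. Since $3(d-1)>d$, the coarea formula shows that the sum of $\beta_Q$ over the cubes with $\ell_Q=2^{-j}$ is at most a constant times
$$
 2^{j(d-1-a)}\int_{|t|>\delta2^j}|t|^{a-1}\Per\{w>t\}\,dt+2^{j(d-r)}\int_{\R^d}\int_{t\in J(x),\,|t|>\delta2^j}|t|^{r-1}\,dt\,dx\,.
$$
Summation over $j$ produces the powers $|t|^{d-2}$ and $|t|^{d-1}$. Hence $\sum_Q\beta_Q\lesssim\cP$. The computation for the second term also gives $\sum_Q(v_Q^r/\kappa_Q^r-1)\lesssim\int v_+^d\,dx$, so only finitely many cubes are active.

It remains to show that $o_Q\lesssim\beta_Q$, and that $n_Q\lesssim\beta_Q$ if $Q$ is active, whenever $\beta_Q$ is small. By \eqref{eq:poincare} there is $c\geq\kappa^a$ with $\langle|F-c|^q\rangle_Q^{1/q}\lesssim\beta_Q\kappa^a$. By H\"older's inequality $\langle|F^q-c^q|\rangle_Q\lesssim\beta_Qc^q$, and therefore $\langle|(v\vee\kappa)^r-c^q|\rangle_Q\lesssim\beta_Qc^q$. This gives $o_Q\lesssim\beta_Q$.

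If $Q$ is active, it also gives $c\geq(3\kappa/2)^a$. Since $F=\kappa^a$ on $\{w\leq0\}$, this set has $\omega_Q$-measure at most $1/2$. The function $G$ vanishes on its complement, so \eqref{eq:poincare} implies $\langle G^q\rangle_Q^{1/q}\lesssim\beta_Q\kappa^a$. It follows that $\langle(v_-\vee\kappa)^r-\kappa^r\rangle_Q\lesssim\beta_Q\kappa^r$. Together with \eqref{eq:active} this proves $n_Q\lesssim\beta_Q$.
\end{proof}

We record two elementary consequences of the definitions. For $1\leq p\leq r/2s$ and $t\geq0$ one has $|t^{2s}-1|^p\lesssim|t^r-1|$. Hence, by \eqref{eq:active}, active cubes satisfy
\begin{equation}\label{eq:oscV}
 \langle|V_+-V_Q|^p\rangle_Q\lesssim o_QV_Q^p,\qquad\langle V_-\rangle_Q\lesssim(o_Q+n_Q)V_Q\,.
\end{equation}
Next, $\dd_\kappa(t,t'):=\min\{1,|\log(t\vee\kappa)-\log(t'\vee\kappa)|\}$ is a pseudo-metric on $\R$ which decreases with $\kappa$. For all cubes, active or not,
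\begin{equation}\label{eq:dist}
 \langle\dd_{\kappa_Q}(v,v_Q)\rangle_Q\lesssim o_Q,\qquad
 \dd_{\kappa_Q\vee\kappa_{Q'}}(v_Q,v_{Q'})\lesssim(o_Q+o_{Q'})\rho^{4d}\quad\text{if $Q,Q'$ are adjacent.}
\end{equation}
The second bound follows from the first, the triangle inequality and \eqref{eq:means}.

\subsection{A symbolic calculus}

Fix a Schwartz function $\psi$ whose unitary Fourier transform is supported in $\{1/2\leq|\xi|\leq2\}$ and satisfies $\sum_{j\in\mathbb Z}(2\pi)^d|\hat\psi(2^j\xi)|^2=1$ for $\xi\neq0$. Put $\psi_Q(x):=\ell_Q^{-d/2}\psi((x-x_Q)/\ell_Q)$ and $\Pi_Q:=|\psi_Q\rangle\langle\psi_Q|$. By Fourier series, $\sum_{\ell_Q=\ell}\Pi_Q=(2\pi)^d|\hat\psi(\ell D)|^2$. Hence
$$
 \sum_Q\Pi_Q=1 .
$$
We write $u_Q:=(\psi_Q,u)$ and $A_{QQ'}:=(\psi_Q,A\psi_{Q'})$. An \emph{atom} at $Q$ is a function $\ell_Q^{-d/2}\phi((x-x_Q)/\ell_Q)$, where $\hat\phi$ is supported in $\{1/2\leq|\xi|\leq2\}$ and each of its derivatives is $O(1)$. Atoms at non-adjacent cubes are orthogonal. For adjacent cubes their inner product is $O(\rho^{-n})$. Here and below, a bound containing $\rho^{-n}$ holds for every $n$.

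An operator $A$ is \emph{local} if $A_{QQ'}=O(\rho^{-n})$, and $A_{QQ'}=0$ unless $\ell\asymp\ell'$. Local operators are bounded by Schur's test. A local operator is a \emph{remainder} if, in addition,
\begin{equation}\label{eq:rem}
 |A_{QQ'}|\lesssim\sum_{P:\,\ell_P\asymp\ell_Q}o_P\,\rho(Q,P)^{-n}\rho(P,Q')^{-n}.
\end{equation}
The adjoint of a remainder and its product with a local operator are remainders. By Lemma~\ref{osc} a remainder satisfies
$$
 \|A\|_1\lesssim\|A\|_*:=\sum_{Q,Q'}|A_{QQ'}|\lesssim\cP .
$$
Multiplication by a local operator is bounded with respect to $\|\cdot\|_*$. A \emph{weight} is an operator $W=\sum_Qm_Q\Pi_Q$ with summable coefficients $m_Q\geq0$. It satisfies $\|W\|_*\asymp\tr W\asymp\sum_Qm_Q$. If $A$ is self-adjoint and $\|A\|_*<\infty$, then
\begin{equation}\label{eq:dom}
 \pm A\leq W\qquad\text{for the weight with }m_Q=\sum_{Q'}|A_{QQ'}|\,.
\end{equation}

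A \emph{symbol} is a smooth function $a(t,\xi)$ on $\R\times(\R^d\setminus\{0\})$ which satisfies $|(t\partial_t)^k\partial_\xi^\alpha a|\lesssim|\xi|^{-|\alpha|}$ for all $k,\alpha$ and does not depend on $t$ for $t\leq4\delta|\xi|$. We define
$$
 \Op(a):=\sum_Qa(v_Q,D)\Pi_Q,\qquad I(a):=\iint a(v(x),\xi)\,\frac{dx\,d\xi}{(2\pi)^d}\,.
$$
If $a$ does not depend on $t$, then $\Op(a)=a(D)$. For a unit vector $e$ we write $\partial a:=e\cdot\nabla_\xi a$ and $\partial A:=i[A,e\cdot x]$. The latter is the derivative at $\tau=0$ of $e^{-i\tau e\cdot x}Ae^{i\tau e\cdot x}$.

\begin{lemma}\label{calculus}
Let $a$ and $b$ be symbols.
\begin{enumerate}
\item $\Op(a)$ is local, and the following operators are remainders:
$$
 \Op(a)^*-\Op(\bar a),\quad\Op(a)\Op(b)-\Op(ab),\quad\sum_Qa(v_Q,D)\Pi_Qb(v_Q,D)-\Op(ab).
$$
\item If $a(0,\cdot)=0$, then $\Op(a)$ has finite rank and $\tr\Op(a)=I(a)+O(\sum_Qo_Q)$.
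\item If $a$ and $b$ are constant for $\xi$ outside $\{1/2\leq|\xi|\leq3\}$, then only cubes with $\ell_Q\asymp1$ occur in the errors in (1) and (2). In this case $\partial^k\Op(a)-\Op(\partial^ka)$ is a remainder involving only such cubes, and $\partial$ preserves this class of remainders.
\end{enumerate}
The resulting bounds on operator norms, traces and trace norms in (1) and (2) are linear in the symbol bounds of each of $a$ and $b$, and use a number of derivatives depending only on $d$.
\end{lemma}

\begin{proof}
On the Fourier support of an atom at $P$, the symbol does not depend on $t\leq2\kappa_P$. If $Q$ is adjacent to $P$, then $\kappa_P\vee\kappa_Q\leq2\kappa_P$. So by \eqref{eq:dist}, the operator $a(v_P,D)-a(v_Q,D)$ maps an atom at $P$ to $O((o_P+o_Q)\rho(P,Q)^{4d})$ times an atom at $P$. Now
\begin{equation}\label{eq:freeze}
 \Op(a)-a(v_Q,D)=\sum_P\big(a(v_P,D)-a(v_Q,D)\big)\Pi_P\,.
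\end{equation}
Hence $\Op(a)_{QQ'}=(\psi_Q,a(v_Q,D)\psi_{Q'})$ up to an error of the form \eqref{eq:rem}, and here $v_Q$ may be replaced by $v_{Q'}$. This proves the claim about the adjoint. In the same way we replace all values of $v$ by $v_Q$ in $\sum_P\Op(a)_{QP}\Op(b)_{PQ'}$, and in the matrix of the third operator. Then we use $\sum_P\Pi_P=1$. This proves (1).

In (2) only active cubes contribute to $\Op(a)$, and
$$
 \tr\Op(a)-I(a)=\sum_Q\int_Q\int_{\R^d}\big(a(v_Q,\xi)-a(v(x),\xi)\big)|\hat\psi(\ell_Q\xi)|^2\,d\xi\,dx\,.
$$
Each term is $O(o_Q)$ by \eqref{eq:dist}.

The first claim in (3) follows by subtracting the constants. If $\phi$ is an atom at a cube $P$ with $\ell_P\asymp1$, then so is $e\cdot(x-x_P)\phi$. We therefore get the other claims by applying $\partial^k$ to \eqref{eq:freeze} and to the expansion $A=\sum A_{QQ'}|\psi_Q\rangle\langle\psi_{Q'}|$. Finally, the norm bounds use the decay $\rho^{-n}$ only for one $n$, depending on $d$.
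\end{proof}

Let $h$ be a function on $(0,\infty)$ which is constant on $[1/(4\delta),\infty)$ and for which all $(y\partial_y)^kh$ are bounded. We identify it with the symbol $h(|\xi|/t)$, extended by that constant to $t\leq0$. The next lemma computes the potential energy.

\begin{lemma}\label{potential}
Let $h$ be as above and assume that it vanishes for large $y$. For active $Q$ put $\chi_Q:=h(|D|/v_Q)\psi_Q$. There are $m_Q\geq0$ with $\sum m_Q\lesssim\cP$ such that for all $u\in L_2(\R^d)$
$$
 \left|\int V_+\Big|\sum_{Q\ \mathrm{active}}u_QV_Q^{-1/2}\chi_Q\Big|^2dx-\|\Op(h)u\|^2\right|\leq\sum_Qm_Q|u_Q|^2 .
$$
The same holds with $V$ in place of $V_+$, provided $u_Q=0$ for all active cubes with $n_Q>1$.
\end{lemma}

Note that the sum inside the integral equals $|D|^{-s}\Op(y^sh)u$.

\begin{proof}
The difference is a Hermitian form in the $u_Q$. For $\ell\leq\ell'$ its entries are
$$
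 (V_QV_{Q'})^{-1/2}\big(\chi_Q,(V_+-V_Q)\chi_{Q'}\big)+\big((v_Q/v_{Q'})^s-1\big)(\chi_Q,\chi_{Q'}).
$$
By \eqref{eq:means} and \eqref{eq:active}, $(v_Q/v_{Q'})^r\lesssim(\ell'/\ell)^d\rho^{4d}$. Moreover, $|\chi_Q\chi_{Q'}|\lesssim(\ell/\ell')^{d/2}\rho^{-n}\omega_Q$. So by \eqref{eq:oscV} the first term is
$$
 O\big(o_Q(\ell/\ell')^{d/2-sd/r}\rho^{-n}\big),
$$
and the exponent is positive by \eqref{eq:r}. The second term vanishes unless the cubes are adjacent. In that case $v_Q$ and $v_{Q'}$ are at least $\kappa_Q\vee\kappa_{Q'}$, and the term is $O((o_Q+o_{Q'})\rho^{-n})$ by \eqref{eq:dist}. Thus the absolute values of all entries have sum $O(\cP)$, and we take $m_Q$ to be the row sums. For $V$ the argument is the same, with $o_Q+n_Q$ in place of $o_Q$.
\end{proof}

\subsection{Trial operators}\label{sec:trial}

A real symbol $f(y)$, $y=|\xi|/t$, is called a \emph{profile} if it vanishes for large $y$ and
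$$
 f>1\text{ on }(0,1),\qquad f<1\text{ on }(1,\infty),\qquad f'(1)<0,\qquad\liminf_{y\to0}f(y)>1 .
$$
For a compact self-adjoint operator $A$, let $n_>(A)$ and $n_\geq(A)$ be the number of its eigenvalues in $(1,\infty)$ and in $[1,\infty)$.

\begin{proposition}\label{reduction}
For a suitable $\delta$ there are profiles $f_\pm$, depending only on $d$ and $s$, and a weight $W$ with $\tr W\lesssim\cP$ such that
$$
 n_\geq\big(\re\Op(f_-)-W\big)-C\cP\leq N_s(v)\leq n_>\big(\re\Op(f_+)+W\big).
$$
\end{proposition}

\begin{proof}
Both bounds remain true when $W$ is increased. So we let $W$ denote weights with $\tr W\lesssim\cP$ which may grow from line to line. Fix a smooth $0\leq\vartheta\leq1$ with $\vartheta(y)=1$ for $y\leq2$ and $\vartheta(y)=0$ for $y\geq3$.

\emph{Step 1. The lower bound.} Let $u\neq0$ satisfy $u_Q=0$ for all active $Q$ with $n_Q>1$. By Lemma \ref{osc} these are $O(\cP)$ conditions. The function $\phi:=|D|^{-s}\Op(y^s\vartheta)u$ is a finite combination of atoms, and it lies in the form domain by \eqref{eq:oscV}. By Lemmas \ref{potential} and~\ref{calculus},
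\begin{align*}
 \||D|^s\phi\|^2-\int V|\phi|^2dx
 &\leq\|\Op(y^s\vartheta)u\|^2-\|\Op(\vartheta)u\|^2+\|\Op(1-\vartheta)u\|^2+(u,Wu)\\
 &<\big(u,(1-\re\Op(f_-)+W)u\big),
\end{align*}
where $1-f_-:=\vartheta^2(y^{2s}-1)+(1-\vartheta)^2$. To make the last inequality strict we have increased every coefficient of $W$. The function $f_-$ is a profile, and the variational principle gives the lower bound.

\emph{Step 2. A trial operator for the upper bound.} The operator $K:=|D|^{-s}V_+|D|^{-s}$ is compact by Sobolev's inequality. By the Birman-Schwinger principle, $N_s(v)\leq N((1+K)^{-1}-1/2)$. For every bounded $G$,
\begin{equation}\label{eq:trial}
 (1+K)^{-1}\geq G+G^*-G^*G-G^*KG .
\end{equation}
Let $R\geq24$, $\delta:=1/(12R)$ and $\epsilon:=R^{-s/2}$. Put $g_0(y):=y^{2s}/(1+y^{2s})$ and
$$
 g_1:=g_0\cdot\big(\vartheta(y)-\vartheta(4y)\big),\qquad g_2:=g_0\,\vartheta(y/R)-g_1,\qquad g_3:=1-\vartheta(y/R).
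$$
We take $G=\Op(g)$ with $g:=g_1+g_2+g_3$. With $\phi_i:=|D|^{-s}\Op(g_i)u$ we have
\begin{equation}\label{eq:split}
\begin{split}
 (Gu,KGu)\leq{}&\int V_+|\phi_1+\phi_2|^2dx+\epsilon\int V_+|\phi_2|^2dx\\
 &+\frac2\epsilon\int V_+|\phi_3|^2dx+2\left|(\phi_1,V_+\phi_3)\right|.
\end{split}
\end{equation}
Lemma \ref{potential} applies to the first two terms. Call $Q$ \emph{cold} if $\ell_Qv_Q\leq1/R$, and put $\Sigma(u):=\sum_{Q\text{ cold}}|u_Q|^2$. We claim that the last two terms are at most
\begin{equation}\label{eq:claim}
 C_0\,\epsilon\,\Sigma(u)+(u,Wu),\qquad\text{with $C_0$ independent of $R$.}
\end{equation}

\emph{Step 3. High momenta.} We have $\phi_3=\sum_{Q\text{ cold}}u_Q\ell_Q^s\chi_Q'$, where the $\chi'_Q$ are atoms with bounds independent of $R$. Let $\phi_{3,\ell}$ be the part of this sum with $\ell_Q=\ell$. Then $|\phi_{3,\ell}|^2\lesssim\ell^{2s}\sum|u_Q|^2\omega_Q$, the sum being over the same cubes. Let $\gamma:=\min\{s,r-2s\}$. Where $v>0$, the Schwarz inequality gives
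$$
 |\phi_3|^2\lesssim\sum_{\ell\in2^{\mathbb Z}}\big((\ell v)^\gamma+(\ell v)^{-\gamma}\big)|\phi_{3,\ell}|^2 .
$$
By Jensen's inequality it follows that
\begin{equation}\label{eq:fp}
 \int V_+|\phi_3|^2dx\lesssim\sum_{Q\text{ cold}}|u_Q|^2\sum_\pm\big\langle(\ell_Qv_+)^{2s\pm\gamma}\big\rangle_Q\lesssim\epsilon^2\,\Sigma(u),
\end{equation}
with constants independent of $R$.

\emph{Step 4. The cross term.} We have $\phi_1=\sum u_Q\ell_Q^s\chi_Q$ with atoms $\chi_Q$. The sum runs over cubes with $1/6\leq\ell_Qv_Q\leq4$, which are active. For such a $Q$ and a cold $Q'$ we split
$$
 (\ell\ell')^s(\chi_Q,V_+\chi'_{Q'})=(\ell\ell')^sV_Q(\chi_Q,\chi'_{Q'})+\ell'^s(F_Q,\chi'_{Q'}),\qquad F_Q:=\ell^s(V_+-V_Q)\chi_Q\,.
$$
The first term vanishes unless the cubes are adjacent. In that case $v_{Q'}\vee\kappa_Q\vee\kappa_{Q'}\leq v_Q/2$, so $1\lesssim(o_Q+o_{Q'})\rho^{4d}$ by \eqref{eq:dist}. Hence this term is $O((o_Q+o_{Q'})\rho^{-n})$. For $\ell'\geq\ell$ the second term is $O(o_Q(\ell/\ell')^{d/2-s}\rho^{-n})$ by \eqref{eq:oscV}. These entries have total sum $O(\cP)$ and contribute at most $(u,Wu)$.

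It remains to treat the second term for $\ell'<\ell$. Let $p:=\min\{2,r/2s\}$ and $\gamma':=s-d(1/p-1/2)$. Then $\gamma'>0$ by \eqref{eq:r}. We claim that
\begin{equation}\label{eq:cross}
 |(F_Q,\phi_{3,\ell'})|\lesssim o_Q^{1/2}(\ell'/\ell)^{\gamma'}U_{Q,\ell'},\qquad
 U_{Q,\ell'}^2:=\sum_{Q'\text{ cold},\ \ell_{Q'}=\ell'}|u_{Q'}|^2\rho(Q,Q')^{-2d}.
\end{equation}
By scaling we may take $\ell=1$. Let $z(x):=(1+|x-x_Q|)^d$. By \eqref{eq:oscV}, $\|zF_Q\|_{L_p}\lesssim o_Q^{1/p}\lesssim o_Q^{1/2}$. The function $\phi_{3,\ell'}/z$ has $L_2$-norm $O(\ell'^sU_{Q,\ell'})$ and $L_\infty$-norm $O(\ell'^{s-d/2}U_{Q,\ell'})$. So H\"older's inequality gives \eqref{eq:cross}. Since $\sum_Q\sum_{\ell'<\ell}(\ell'/\ell)^{\gamma'}U_{Q,\ell'}^2\lesssim\Sigma(u)$, the remaining contribution is at most
$$
 C\Big(\sum_Qo_Q|u_Q|^2\Big)^{1/2}\Sigma(u)^{1/2}\leq\epsilon\,\Sigma(u)+(u,Wu).
$$
Together with \eqref{eq:fp} this proves \eqref{eq:claim}.

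\emph{Step 5. The upper bound.} For cold $Q$ we have $\vartheta(|D|/v_Q)\psi_Q=0$. Hence, by Lemma \ref{calculus}\,(1),
$$
 \Sigma(u)\leq\sum_Q\big|\big((1-\vartheta(|D|/v_Q))\psi_Q,u\big)\big|^2\leq\big(u,(\re\Op((1-\vartheta)^2)+W)u\big).
$$
Now \eqref{eq:trial}--\eqref{eq:claim} and Lemmas \ref{calculus} and \ref{potential} give $(1+K)^{-1}-1/2\geq\re\Op(a)-W$ with
$$
 a:=2g-g^2-y^{-2s}(g_1+g_2)^2-\epsilon y^{-2s}g_2^2-C_0\epsilon(1-\vartheta)^2-1/2 .
$$
We have $a=g_0-1/2+O(\epsilon)$, uniformly in $y$ and $R$, and $a=g_0-1/2$ on $[3/4,2]$. For $y\geq3R$ the function $a$ equals the constant $a_\infty=1/2-C_0\epsilon$. We fix $R$ so large that $a_\infty>0$ and $f_+:=1-a/a_\infty$ is a profile. The upper bound follows.
\end{proof}

\section{Eigenvalues of the model operator}

\subsection{Statement of the result}

Throughout this section $f$ is a profile and $S:=\re\Op(f)$. Constants may depend on $f$. In view of Proposition \ref{reduction}, Theorem \ref{main3} is a consequence of

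\begin{proposition}\label{model}
Let $Z$ be self-adjoint with $\|Z\|_*\lesssim\cP$. Then
$$
 \tfrac12\big(n_>(S+Z)+n_\geq(S+Z)\big)=L_{0,d}^\cl\int_{\R^d}v_+^d\,dx+O(\cP).
$$
\end{proposition}

We shall count eigenvalues by the phase of a determinant. Let $0<\eta\leq1$, and let $\sigma$ be a function of $\xi$ with $0\leq\sigma\leq1$. We identify functions of $\xi$ with Fourier multipliers and put
$$
 E_\sigma:=e^{i(\eta+1-\sigma)} .
$$
If $X$ is trace class and $\im X\leq0$, then $\im(E_\sigma-X)\geq\sin\eta$. Hence $E_\sigma-X$ is invertible, and the norm of its inverse is at most $1/\sin\eta$. On the convex set of these $X$, let $\cL_\sigma(X)$ be the continuous branch of $\log\det(1-E_\sigma^{-1}X)$ with $\cL_\sigma(0)=0$. Put $\nu_\sigma(X):=\pi^{-1}\im\cL_\sigma(X)$. The derivative of $\cL_\sigma$ at $X$ in the direction $Y$ is
\begin{equation}\label{eq:deriv}
 -\tr Y(E_\sigma-X)^{-1} .
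\end{equation}
Since $\im(E_\sigma-X)^{-1}\leq0$, it follows that
\begin{equation}\label{eq:mono}
 0\leq\nu_\sigma(X+Y)-\nu_\sigma(X)\leq\operatorname{rank}Y\qquad\text{if }Y\geq0 .
\end{equation}
For the upper bound, note that adding $\lambda|u\rangle\langle u|$ with $\lambda\geq0$ multiplies the determinant by $1-\lambda(u,(E_\sigma-X)^{-1}u)$, which stays in the closed upper halfplane. All this remains true if $\sigma$ takes values in the Hermitian matrices.

We shall use $X=\sigma S\sigma$. As $\eta\to0$, the operator $E_\sigma-\sigma S\sigma$ agrees with $1-S$ at momenta where $\sigma=1$ and is absorbing elsewhere. The classical counterparts of $\cL_\sigma(\sigma S\sigma)$ and $\nu_\sigma(\sigma S\sigma)$ are
$$
 \cL_\sigma^\cl:=I\big(\log(1-E_\sigma^{-1}\sigma^2f)\big),\qquad\nu_\sigma^\cl:=\pi^{-1}\im\cL_\sigma^\cl,
$$
with the principal branch of the logarithm. The integrand is supported in $\{4\delta|\xi|\leq v(x)\}$, a set of finite measure. By dominated convergence,
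\begin{equation}\label{eq:limit}
 \lim_{\eta\to0}\nu_1(S+Z)=\tfrac12\big(n_>(S+Z)+n_\geq(S+Z)\big),\qquad\lim_{\eta\to0}\nu_1^\cl=L_{0,d}^\cl\int v_+^d\,dx\,.
\end{equation}
Thus it suffices to prove $\nu_1(S+Z)=\nu_1^\cl+O(\cP)$, \emph{uniformly in} $\eta$.

\subsection{Motion in one direction}

\begin{lemma}\label{oneway}
Let $\zeta\neq0$, and let $0\leq\sigma\leq1$ be supported in the ball $B(\zeta,|\zeta|/2)$ with $|\partial_\xi^\alpha\sigma|\lesssim|\zeta|^{-|\alpha|}$ for all $\alpha$. Let $W$ be a weight involving only cubes with $\ell_Q|\zeta|\asymp1$. Then, uniformly in $\eta$ and $\zeta$,
$$
 \big|\nu_\sigma(\sigma S\sigma\pm W)-\nu_\sigma^\cl\big|\lesssim m:=\tr W+\sum_{\ell_Q|\zeta|\asymp1}o_Q\,.
$$
\end{lemma}

\begin{proof}
After a dyadic dilation we may assume that $1\leq|\zeta|<2$, so that Lemma \ref{calculus}\,(3) applies. We use the derivation $\partial$ with $e=\zeta/|\zeta|$. The terms of $W$ with $m_Q>1$ have total rank $O(m)$, and by \eqref{eq:mono} we may drop them. By \eqref{eq:mono} it also suffices to prove the lemma for a larger weight of trace $O(m)$.

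\emph{Step 1. A positive commutator.} Let $A:=E_\sigma-\sigma S\sigma$ and $c:=E_\sigma-\sigma^2f$. We claim that there are constants $M,c_0>0$ with
\begin{equation}\label{eq:mourrecl}
 \re\partial c+M|c|^2\geq2c_0\qquad\text{for all }t,\ \xi\text{ and }\eta .
\end{equation}
Suppose that $|c|\leq\epsilon$ at some point, with $\epsilon$ small. Since $\im c=\sin(\eta+1-\sigma)$, we have $1-\sigma\lesssim\epsilon$ there. The function $1-\sigma$ is non-negative and has bounded second derivatives, so $|\nabla\sigma|\lesssim\sqrt\epsilon$. Moreover, $|f(y)-1|\lesssim\epsilon$, which forces $y=|\xi|/t$ to be close to $1$. Therefore
$$
 \re\partial c=-yf'(y)\,\frac{e\cdot\xi}{|\xi|^2}+O(\sqrt\epsilon).
$$
This is bounded below by a positive constant, since $e\cdot\xi\geq1/2$ and $|\xi|\leq3$ on $\supp\sigma$. Where $|c|>\epsilon$, \eqref{eq:mourrecl} holds for large $M$ because $\partial c$ is bounded.

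By \eqref{eq:mourrecl}, $b:=(\re\partial c+M|c|^2-c_0)^{1/2}$ is a symbol. By Lemma \ref{calculus}, the operator $\re\partial A+MA^*A-c_0-\Op(b)^*\Op(b)$ is a remainder involving only cubes with $\ell_Q\asymp1$. By \eqref{eq:rem} and \eqref{eq:dom} it is dominated by a weight of trace $O(m)$ with bounded coefficients, which we can choose independent of $\eta$. We add this weight to $W$. Then
\begin{equation}\label{eq:mourre}
 \re\partial A+MA^*A\geq c_0-W,\qquad\|\partial^kW\|\lesssim1,\qquad\|\partial^kW\|_1\lesssim m\quad(k\geq0).
\end{equation}

\emph{Step 2. Deformation.} Let $k$ be a large integer, to be fixed in Step 3. For an operator or a symbol $Y$ put
$$
 Y_\theta:=\sum_{j=0}^k\frac{(i\theta)^j}{j!}\,\partial^jY,\qquad\text{so that}\qquad
 \Big(\frac d{d\theta}-i\partial\Big)Y_\theta=-\frac{i^{k+1}\theta^k}{k!}\,\partial^{k+1}Y .
$$
Let $B:=A+iW$. For $0<\theta\leq1/2$, \eqref{eq:mourre} gives
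$$
 \im B_\theta\geq W+\theta\re\partial A-C\theta^2\geq\tfrac12W+c_0\theta-M\theta A^*A-C\theta^2 .
$$
Moreover, $\|Au\|^2\lesssim\|B_\theta u\|^2+(u,Wu)+\theta^2\|u\|^2$. Hence there is a constant $\theta_0>0$ such that for $0<\theta\leq\theta_0$
$$
 \tfrac12c_0\theta\|u\|^2\leq\|B_\theta u\|\,\|u\|+C\theta\|B_\theta u\|^2 .
$$
Thus $\|B_\theta u\|\gtrsim\theta\|u\|$. The family $B_\theta$ is norm continuous and $B_0$ is invertible, so by the stability of the index every $B_\theta$ is invertible. The same argument applies to the symbol. We obtain
\begin{equation}\label{eq:inverse}
 \|B_\theta^{-1}\|\lesssim\theta^{-1},\qquad|c_\theta|\gtrsim\theta\qquad\text{for }0<\theta\leq\theta_0 .
\end{equation}

\emph{Step 3. Traces.} Let $(U,b)$ be either $(\sigma S\sigma,\sigma^2f)$ or $(W,0)$. We claim that
\begin{equation}\label{eq:trace}
 \tr UB^{-1}=I(b/c)+O(m).
\end{equation}
Write $Y\approx a$ if $\|Y\|\lesssim\theta^{-C_1}$ and $\|Y-\Op(a)\|_1\lesssim\theta^{-C_1}m$, with an exponent $C_1$ depending only on $d$. By Lemma \ref{calculus} and \eqref{eq:mourre}, $\partial^jU\approx\partial^jb$ and $\partial^jB\approx\partial^jc$. By \eqref{eq:inverse}, $1/c_\theta$ is a symbol whose bounds of order $j$ are $O(\theta^{-j-1})$. Since
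$$
 B_\theta^{-1}-\Op(1/c_\theta)=B_\theta^{-1}\big(1-B_\theta\Op(1/c_\theta)\big),
$$
we also have $B_\theta^{-1}\approx1/c_\theta$. By Lemma \ref{calculus} these relations may be multiplied.

Consider the function $\Phi(\theta):=\tr U_\theta B_\theta^{-1}-I(b_\theta/c_\theta)$. It is continuous on $[0,\theta_0]$ because $\eta>0$, and $\Phi(\theta_0)=O(m)$ by Lemma \ref{calculus}\,(2). The trace is invariant under conjugation by $e^{i\tau e\cdot x}$, and $I$ is invariant under translations in $\xi$. So $\tr\partial(U_\theta B_\theta^{-1})=0$ and $I(\partial(b_\theta/c_\theta))=0$. In computing $\Phi'$ we may therefore apply $d/d\theta-i\partial$ under the trace and under the integral. We find that $\Phi'(\theta)$ is $-i^{k+1}\theta^k/k!$ times
$$
 \tr\Big((\partial^{k+1}U)B_\theta^{-1}-U_\theta B_\theta^{-1}(\partial^{k+1}B)B_\theta^{-1}\Big)
 -I\Big(\frac{\partial^{k+1}b}{c_\theta}-\frac{b_\theta\,\partial^{k+1}c}{c_\theta^2}\Big).
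$$
This difference is $O(\theta^{-C_1}m)$, where $C_1$ does not depend on $k$. We choose $k\geq C_1$. Then $\Phi'=O(m)$, and hence $\Phi(0)=O(m)$. This is \eqref{eq:trace}.

\emph{Step 4. The determinant with an absorbing weight.} Let $X:=\sigma S\sigma-iW$. Then
$$
 \frac d{d\eta}\big(\cL_\sigma(X)-\cL_\sigma^\cl\big)=i\tr XB^{-1}-iI(\sigma^2f/c)=O(m)
$$
by \eqref{eq:trace}. For $\eta=1$ we write
$$
 \cL_\sigma(X)-\cL_\sigma^\cl=-\int_0^1\left(\tr X(E_\sigma-\lambda X)^{-1}-I\Big(\frac{\sigma^2f}{E_\sigma-\lambda\sigma^2f}\Big)\right)d\lambda\,.
$$
Here both inverses are bounded by $1/\sin1$, so the integrand is $O(m)$ directly by Lemma \ref{calculus}. Thus, for all $0<\eta\leq1$,
\begin{equation}\label{eq:absorbing}
 \cL_\sigma(\sigma S\sigma-iW)=\cL_\sigma^\cl+O(m).
\end{equation}

\emph{Step 5. Real coupling.} The function $G(z):=\cL_\sigma(\sigma S\sigma-zW)$ is analytic in the upper halfplane and continuous up to the real line. By \eqref{eq:deriv}, $F:=-G'$ has non-negative imaginary part. By \eqref{eq:trace}, $F(i)=-\tr WB^{-1}=O(m)$. We use the Nevanlinna representation
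$$
 F(z)=\alpha+\beta z+\int_\R\Big(\frac1{t-z}-\frac t{1+t^2}\Big)d\mu(t),\qquad F(i)=\alpha+i\beta+i\int_\R\frac{d\mu(t)}{1+t^2}\,,
$$
with $\alpha\in\R$, $\beta\geq0$ and $\mu\geq0$. It shows that $|F(x+i)|\lesssim|F(i)|$ for $|x|\leq1$, and that
$$
 \int_0^1|\re F(iy)|\,dy\leq|\alpha|+\int_{t\neq0}\Big|\arctan\frac1t-\frac t{1+t^2}\Big|\,d\mu(t)\lesssim|F(i)|\,.
$$
The last bound applies equally to $F(\cdot\pm1)$. We integrate $G'$ from $i$ to $\pm1+i$ and then down to $\pm1$. On the vertical segment only $\re F$ contributes to $\im G$. Hence $\im G(\pm1)=\im G(i)+O(m)$, and the lemma follows from \eqref{eq:absorbing}.
\end{proof}

\subsection{Proof of Proposition \ref{model}}\label{sec:cut}

Choose points $\zeta_1,\zeta_2,\ldots$ such that the balls $B(\zeta_l,|\zeta_l|/8)$ cover $\R^d\setminus\{0\}$ and each annulus $\{2^j\leq|\xi|<2^{j+1}\}$ contains a bounded number of the points. Let $a_l,b_l,c_l$ be smooth functions of $\xi$ with values in $[0,1]$ and support in $B_l:=B(\zeta_l,|\zeta_l|/2)$, such that
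$$
 a_l=1\text{ on }B(\zeta_l,|\zeta_l|/8),\qquad b_l=1\text{ on }\supp a_l,\qquad c_l=1\text{ on }\supp b_l .
$$
We take them to be translates and dilates of three fixed functions. Put
$$
 \sigma_0:=1,\qquad\sigma_l:=(1-a_1)\cdots(1-a_l),\qquad\sigma_l':=c_l\sigma_{l-1},\qquad\sigma_l'':=c_l\sigma_l .
$$
The balls $B_l$ have bounded overlap. Hence all these functions obey uniform symbol bounds, and Lemma \ref{oneway} applies to $\sigma_l'$ and $\sigma_l''$. Moreover, $\sigma_l\to0$ pointwise on $\R^d\setminus\{0\}$.

\emph{Step 1. Inclusion-exclusion.} Fix $L$ and index the coordinates of $\C^{L+1}$ by $0,\ldots,L$. Let $O_l(\xi)$ be the rotation by the angle $\pi b_l(\xi)/2$ in the plane of the coordinates $0$ and $l$. In this plane,
$$
 O_l\diag(\sigma_{l-1},\sigma_l'')\,O_l^*=\diag(\sigma_l,\sigma_l').
$$
Indeed, where $a_l\neq0$ the rotation exchanges the two entries, and $c_l=1$. Where $a_l=0$ and $b_l\neq0$, all four entries are equal. Where $b_l=0$, we have $O_l=1$ and $\sigma_l=\sigma_{l-1}$. Thus $O:=O_L\cdots O_1$ conjugates $\diag(1,\sigma_1'',\ldots,\sigma_L'')$ into
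$$
 \boldsymbol\sigma:=\diag(\sigma_L,\sigma_1',\ldots,\sigma_L').
$$
In particular, at every $\xi$ the two diagonals are permutations of each other. Therefore
\begin{equation}\label{eq:iecl}
 \nu_1^\cl+\sum_{l=1}^L\nu_{\sigma_l''}^\cl=\nu_{\sigma_L}^\cl+\sum_{l=1}^L\nu_{\sigma_l'}^\cl\,.
\end{equation}
As a Fourier multiplier, $O$ is unitary in $L_2(\R^d,\C^{L+1})$. Put $\mathbf S:=O\diag(S+Z,S,\ldots,S)\,O^*$. The unitary invariance of the determinant gives the exact identity
\begin{equation}\label{eq:ie}
 \nu_1(S+Z)+\sum_{l=1}^L\nu_{\sigma_l''}(\sigma_l''S\sigma_l'')=\nu_{\boldsymbol\sigma}(\boldsymbol\sigma\mathbf S\boldsymbol\sigma).
\end{equation}

\emph{Step 2. The operator $\mathbf S$ is almost diagonal.} Write $O=1+O'$. The entries of $O'$ are real symbols with uniform bounds. For $l\geq1$, those in the $l$-th row and column are supported in $B_l$. Let $Y^{kl}:=\mathbf S_{kl}-\delta_{kl}S$. Then
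$$
 Y^{kl}=O'_{kl}S+SO'_{lk}+\sum_jO'_{kj}SO'_{lj}+O_{k0}ZO_{l0}\,.
$$
By Lemma \ref{calculus}, each term containing $S$ differs by a remainder from $\Op$ of the product of its symbols. These products add up to $f\cdot(OO^*-1)_{kl}=0$. For a given cube $Q$, only a bounded number of all these remainders have a non-zero row $Q$. Likewise, $O_{k0}\psi_Q$ is an atom at $Q$, and it is non-zero only for a bounded number of $k$. Hence
\begin{equation}\label{eq:Y}
 |Y^{kl}_{QQ'}|\leq y^{kl}_{QQ'},\qquad\sum_{k,l\geq0}\ \sum_{Q,Q'}y^{kl}_{QQ'}\lesssim\cP,
\end{equation}
with numbers $y^{kl}_{QQ'}$ that do not depend on $L$.

\emph{Step 3. Conclusion.} We keep $\eta>0$ fixed and let $L\to\infty$. Then $\sigma_L\to0$ strongly and $\nu_{\sigma_L}^\cl\to0$. Since $S$ has finite rank, \eqref{eq:Y} and dominated convergence show that the zeroth row and column of $\boldsymbol\sigma\mathbf S\boldsymbol\sigma$ tend to zero in trace norm. By \eqref{eq:deriv}, deleting them changes the right side of \eqref{eq:ie} by $o(1)$.

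What remains is the sum of $\bigoplus_{l\geq1}\sigma_l'S\sigma_l'$ and the self-adjoint operator $\mathbf Y:=(\sigma_k'Y^{kl}\sigma_l')_{k,l\geq1}$. We use \eqref{eq:Y} and take row sums as in \eqref{eq:dom}. This gives
$$
 \pm\mathbf Y\leq\bigoplus_{l=1}^LW_l,\qquad\sum_{l=1}^L\tr W_l\lesssim\cP,
$$
where the weight $W_l$ involves only cubes with $\ell_Q|\zeta_l|\asymp1$. By the monotonicity \eqref{eq:mono}, the right side of \eqref{eq:ie} lies, up to $o(1)$, between the two numbers
$$
 \sum_{l=1}^L\nu_{\sigma_l'}(\sigma_l'S\sigma_l'\pm W_l).
$$
We apply Lemma \ref{oneway} to each of these terms, and to each term of the sum on the left side of \eqref{eq:ie}. Every cube satisfies $\ell_Q|\zeta_l|\asymp1$ for a bounded number of $l$. So by Lemma \ref{osc} the errors add up to $O(\cP)$. Comparing with \eqref{eq:iecl} and letting $L\to\infty$, we obtain
$$
 \nu_1(S+Z)=\nu_1^\cl+O(\cP),
$$
uniformly in $\eta$. By \eqref{eq:limit} this proves Proposition \ref{model}, and with it Theorem \ref{main3}. \qed

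\end{document}
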